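# Eigenvalues of primitive association schemes need not be cyclotomic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Norton asked in 1980 whether the eigenvalues of a commutative association scheme always lie in a cyclotomic field, as they do for schemes arising from permutation groups. We show that they need not, even for primitive symmetric schemes, and we determine all the fields that occur. More generally, every finite-dimensional rational algebra with a positive involution is, up to factors $\mathbb Q$, the adjacency algebra of a primitive scheme.

## 1. Introduction

A *scheme* (association scheme, or homogeneous coherent configuration) $\mathcal X$ is a family of nonzero square $0/1$ matrices $A_0=I,A_1,\dots,A_s$ with three properties:

- their sum is the all-ones matrix $J$;
- each transpose $A_i^T$ is a member $A_{i^*}$ of the family;
- their rational span $\mathbb Q\mathcal X$ is closed under multiplication.

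The *rank* is $s+1$, the *degree* is the order of the matrices, and the *valency* $n_i$ is the row sum of $A_i$. The scheme is *primitive* if the digraphs $A_1,\dots,A_s$ are connected. The *splitting field* of a commutative scheme is the field generated by the eigenvalues of the $A_i$.

Neumann's analysis of primitive groups of degree $3p$ [13] uses two kinds of information about the scheme of orbitals. The first consists of trace identities and Perron–Frobenius bounds. These hold for all primitive schemes, and Anagnostopoulou-Merkouri and Cameron [1] extracted this part of his argument. The second is arithmetic: the characters take values in a cyclotomic field, whose Galois group then permutes the eigenvalues [13, §§2, 5, 7 and Lemma 6.12]. This information comes from the group. Whether it too has a combinatorial explanation is a question asked by Norton at Oberwolfach in 1980 and recorded by Bannai and Ito [2]:

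> Do the eigenvalues of every commutative scheme lie in a cyclotomic field?

**Previous results.** The answer is yes for commutative schemes of orbitals, and for schemes with rational Krein parameters (Munemasa [11]). Herman and Maleki [5] proved it for rank at most 4 and for nonsymmetric schemes of rank 5, and they survey further positive cases. They also found feasible parameter sets of rank 5 with noncyclotomic eigenvalues, but no scheme realizing one.

In a noncommutative scheme an individual $A_i$ can have noncyclotomic eigenvalues. To my knowledge, however, no scheme with a noncyclotomic character value was known (see [5]). Hanaki and Uno's determination of the character tables of schemes of prime degree [4] assumes cyclotomicity.

**New results.** A *positive algebra* is a finite-dimensional unital $\mathbb Q$-algebra with an involution $*$ such that $\operatorname{Tr}(aa^*)>0$ for $a\ne0$. Here $\operatorname{Tr}$ is the trace of the left regular representation. Every $\mathbb Q\mathcal X$ is positive under transposition, because left multiplications by $a$ and $a^T$ are adjoint for the form $\operatorname{tr}(x^Ty)$. We show that positivity is the only restriction on its direct factors. Isomorphisms below respect involutions.

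**Theorem 1.** *Let $\mathcal A$ be a positive algebra of dimension $n\ge2$. There are infinitely many primitive schemes $\mathcal X$, of rank $2n+3$ and of degree a power of $4$, such that*
$$\mathbb Q\mathcal X\cong \mathcal A\times\mathbb Q^{\,n+3}.$$

**Corollary 2.** *A finite Galois extension of $\mathbb Q$ is the splitting field of a symmetric scheme if and only if it is totally real. It is the splitting field of a commutative scheme if and only if it is totally real or a CM field. In both cases the scheme can be chosen primitive.*

For example, $x^3-4x+1$ is irreducible of discriminant $229$, so it defines a totally real cubic field whose normal closure has group $S_3$. Theorem 1 gives a primitive symmetric scheme of rank 9 with noncyclotomic eigenvalues. A totally real quintic with group $S_5$ gives one of rank 13 with eigenvalues that cannot be expressed by radicals.

**Corollary 3.** *A finite-dimensional simple $\mathbb Q$-algebra is a Wedderburn component of the adjacency algebra of a scheme if and only if it admits a positive involution. The scheme can be chosen primitive.*

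These simple algebras were classified by Albert; see [10, §21].

**Method.** In §3 we represent $\mathcal A$ by $\{0,\pm1\}$-matrices with disjoint supports. In §4 we turn these into an imprimitive scheme, which already answers Norton's question. In §5 we make the scheme primitive.

Lemma 2.3 is a form of the Wallis–Fon-Der-Flaass construction of strongly regular graphs [14, 3, 12]. The use of cosets in finite fields to build designs follows Wilson [15].

## 2. Tools

We use Weil's bound [9, Theorem 5.41]. Let $\chi$ be a multiplicative character of $\mathbb F_q$ of order $k>1$. If a monic polynomial $g$ is not a $k$-th power and has $s$ distinct roots, then $|\sum_t\chi(g(t))|\le(s-1)\sqrt q$.

**Lemma 2.1.** *Fix $e$ and $s$. Let $F=\mathbb F_q$ be sufficiently large, let $H\le F^\times$ have index $e$, and let $a_1,\dots,a_s\in F$ be distinct.*

*(a) Given cosets $H_1,\dots,H_s$ of $H$, there is $t\in F$ with $t+a_j\in H_j$ for all $j$.*

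*(b) Given cosets $H_{ij}$ for $1\le i<j\le s$, there are $t_1,\dots,t_s\in F$ with $t_j-t_i\in H_{ij}$.*

*(c) Suppose $q$ is even and $V$ is an $\mathbb F_2$-space with $|V|\le s$. Given cosets $H_v$ for $v\in V\setminus 0$, there is a linear map $\rho:V\to F$ with $\rho(v)\in H_v$ for all $v\ne0$.*

*(d) If the integers $k_j$ are not all divisible by $q-1$, then $\prod_j(t+a_j)^{k_j}$ is not constant on $F\setminus\{-a_1,\dots,-a_s\}$.*

*Proof.* For (a), expand the indicator functions of the cosets in characters. Weil's bound shows that there are $q/e^s+O_{e,s}(\sqrt q)$ solutions.

For (b), choose the $t_j$ successively using (a).

For (c), embed $V$ in the additive group of $F$ and put $\rho(v)=v(v+t)$, where $t+v\in v^{-1}H_v$ for all $v\ne0$.

For (d), reduce to $0\le k_j<q-1$ and apply a character of order $q-1$. Constancy would give $q-2s\le(s-1)\sqrt q$, which fails for large $q$. ∎

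Let $K_v^{(k)}$ be the digraph on $v$ vertices with one arc of each of $k$ colours from each vertex to each other vertex. Let $\mathcal G$ be a finite family of loopless digraphs with arcs in these colours, each having at most one arc on any ordered pair. The *arc vector* of a member, in $\mathbb Z^k$, counts its arcs by colour. The *degree vector* of a vertex, in $\mathbb Z^{2k}$, lists its in- and out-degrees by colour.

**Theorem 2.2** (Lamken–Wilson [8]). *Suppose the all-ones vector $\mathbf 1$ is a combination of the arc vectors with strictly positive rational coefficients. Let $\alpha$ and $\beta$ be the least positive integers such that $\alpha\mathbf 1$ is an integer combination of degree vectors and $\beta\mathbf 1$ is an integer combination of arc vectors. Then $K_v^{(k)}$ decomposes into copies of members of $\mathcal G$ for all large $v$ with $\alpha\mid v-1$ and $\beta\mid v(v-1)$.*

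The one-colour case includes Wilson's theorem [16]: if $\Gamma$ is a $k$-regular graph on $w$ vertices, then $K_v$ decomposes into copies of $\Gamma$ for all large $v$ with $k\mid v-1$ and $kw\mid v(v-1)$.

Every positive integer $r$ divides the order of a Hadamard matrix: apply Paley's construction to a prime congruent to $-1$ modulo $4r$.

A *family of copies* of a finite set $C$ in a finite set $U$ is a finite nonempty indexed family of injections $c:C\to U$. We write $x\in c$ when $x$ is in the image of $c$.

Suppose that for each $x\in c$ we are given a vector $g_{x,c}\in\{\pm1\}^h$, and that for each fixed $x$ these vectors are pairwise orthogonal. For a matrix $M$ indexed by $C$, define $\widetilde M$ on $U\times\{1,\dots,h\}$ to have $(x,y)$ block
$$\sum_{c\ni x,y}M(c^{-1}x,c^{-1}y)\,g_{x,c}\,g_{y,c}^{T}. \tag{1}$$

**Lemma 2.3.** *The map $M\mapsto\widetilde M/h$ is linear, injective and multiplicative, and commutes with transposition. It sends $I$ to the orthogonal projection onto the span of the vectors $e_x\otimes g_{x,c}$.*

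*Proof.* Let $V$ have columns $e_{c(u)}\otimes g_{c(u),c}$, indexed by the pairs $(c,u)$. Then $V^TV=hI$ and $\widetilde M=V(\bigoplus_cM)V^T$. ∎

## 3. Signed bases

Fix a positive algebra $\mathcal A$ of dimension $n=d+1\ge2$.

**Proposition 3.1.** *There are nonzero $\{0,\pm1\}$-matrices $S_1,\dots,S_d$, each symmetric or skew-symmetric, with zero diagonals and pairwise disjoint supports, such that $I,S_1,\dots,S_d$ span an algebra isomorphic to $\mathcal A$.*

We start with any rational representation and regard its entries as vectors in $\mathbb Q^d$. Two operations change the distribution of these vectors. Their only invariant turns out to be the second moment, so all the vectors can be moved onto the coordinate axes.

### Models and profiles

The form $\operatorname{Tr}(a^*b)+\operatorname{Tr}(b^*a)$ on $\mathcal A$ is positive definite, and left multiplications by $c$ and $c^*$ are adjoint for it. By diagonalization and the four-square theorem, the orthogonal sum of four copies of this form has a rational orthonormal basis. So there is a unital embedding $\pi:\mathcal A\to M_N(\mathbb Q)$ with $\pi(a^*)=\pi(a)^T$.

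Symmetric and skew elements are orthogonal for the form $\operatorname{tr}(\pi(a)\pi(b)^T)$. Choose an orthogonal basis $1,b_1,\dots,b_d$ of $\mathcal A$ for this form, with $b_i^*=\varepsilon_ib_i$ and $\varepsilon_i=\pm1$.

A *model* on a finite set $C$ consists of rational matrices $M_1,\dots,M_d$ indexed by $C$ such that:

- each $M_i$ has zero diagonal and $M_i^T=\varepsilon_iM_i$;
- for some rational $\lambda>0$, the linear map $1\mapsto I$, $b_i\mapsto M_i/\lambda$ is an injective homomorphism.

A model also comes with a chosen orientation $(u,v)$, called an *arc*, of each pair of distinct elements of $C$. The *value* of an arc is
$$z_{uv}=(M_1(u,v),\dots,M_d(u,v))\in\mathbb Q^d.$$

Let $\mathcal P$ be the rational vector space generated by symbols $[z]$, for $z\in\mathbb Q^d$, subject to $[0]=0$ and $[-z]=[z]$. Let $\mathcal P^+$ be the cone of nonnegative combinations of these symbols. Define a linear map $\sigma$ on $\mathcal P$ by $\sigma[z]=zz^T$.

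The *profile* of a model is $\sum_{\text{arcs}}[z_{uv}]$. An element of $\mathcal P^+$ is *realizable* if it is a positive rational multiple of a profile.

**Lemma 3.2.** *There is a realizable $\mu$ for which $\sigma(\mu)$ is diagonal and positive definite.*

*Proof.* Index the coordinates of $\mathbb Q^N$ by $\mathbb Z/N$, and take a Hadamard matrix $(H_{xj})$ of order $h$ divisible by $N$. The vectors
$$\sum_{j=1}^hH_{xj}\,e_{u+j}\otimes e_j\qquad(u\in\mathbb Z/N,\ 1\le x\le h)$$
form an orthogonal basis, and each has squared length $h$. Let $M_i$ be the matrix of $\pi(b_i)\otimes I_h$ in this basis. Every diagonal entry of $M_i$ equals $\operatorname{tr}\pi(b_i)/N=0$, so we have a model.

Take the direct sum of two copies with opposite orientations. Its profile $\mu$ satisfies
$$\sigma(\mu)_{ij}=\operatorname{tr}(M_iM_j^T)=h\operatorname{tr}(\pi(b_i)\pi(b_j)^T).$$
This matrix is diagonal and positive definite by the choice of the $b_i$. ∎

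### Two moves

For $\kappa\in\mathcal P^+$, nonzero $a,b\in\mathbb Q^d$ and positive rationals $w,t$, consider the moves
$$\kappa+w[a]\ \longrightarrow\ \kappa+wt^{-2}[ta], \tag{S}$$
$$\kappa+w([a]+[b])\ \longrightarrow\ \kappa+\tfrac w2([a+b]+[a-b]). \tag{P}$$

Suppose the left side of a move is realizable. Replacing a model by a direct sum of copies, we may assume that the term to be changed is contributed by an actual set of arcs. For (P), we may assume these arcs come in disjoint pairs, with values $\pm a$ and $\pm b$.

**Lemma 3.3.** *Move* (S) *preserves realizability.*

*Proof.* As in [6], put $W_0=(0)$ and
$$W_{k+1}=\begin{pmatrix}W_k&I\\ I&-W_k\end{pmatrix}.$$
Then $W_k$ is a symmetric $\{0,\pm1\}$-matrix with $W_k^2=kI$.

Write $t=k'/k$ with positive integers $k,k'$. For a pair $e\subseteq C$, put $k_e=k$ if its arc is to be changed, and $k_e=k'$ otherwise. Form a list of weighted subsets of $C$ as follows. For each pair $e=\{u,v\}$, include $\{u\}$ and $\{v\}$ with weight $k_e$, and $\{u,v\}$ with weight $kk'/k_e$.

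Fix a pair $f$, and multiply the weights of the listed subsets containing exactly one element of $f$. The pair $e=f$ contributes $k_f^2$. Each of the $2(|C|-2)$ pairs meeting $f$ in one element contributes $kk'$. The other pairs contribute $1$. The product is therefore $w_f^2$, where
$$w_f=k_f(kk')^{|C|-2}.$$

For $u\in C$, let $O_u$ be a tensor product with one factor for each listed subset. For a subset of weight $j$, the factor is $W_j/\sqrt j$ if the subset contains $u$, and the identity of the same order otherwise. The $O_u$ are orthogonal matrices of a common order $h$. For $f=\{u,v\}$, the matrix $w_fO_uO_v^T$ has entries $0,\pm1$, and exactly $hw_f^2$ of them are nonzero.

The matrices with blocks $M_i(u,v)O_uO_v^T$ are thus rational, and they are simultaneously orthogonally similar to the $M_i\otimes I_h$. They form a model, which we orient compatibly with $C$. Multiply this model by $k'(kk')^{|C|-2}$. Its profile becomes proportional to
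$$\sum_f (k_f/k')^2\,\big[(k'/k_f)z_f\big],$$
as required. ∎

**Lemma 3.4.** *Move* (P) *preserves realizability.*

*Proof.* Partition the arcs into classes: the chosen pairs, and singletons for all other arcs. Say there are $k$ classes.

Take a large prime $q\equiv2k+1\pmod{4k}$. The subgroup $H\le\mathbb F_q^\times$ of index $2k$ has odd order, so its cosets can be listed as $\pm H_1,\dots,\pm H_k$. By Lemma 2.1(b), choose $t_u\in\mathbb F_q$, for $u\in C$, such that $t_v-t_u\in H_j$ for every arc $(u,v)$ in class $j$. Take the copies
$$u\longmapsto\eta t_u+g\qquad(\eta\in H,\ g\in\mathbb F_q).$$

Every point lies in $r=|C||H|$ copies. Say that $(x,y)$ has type $j$ if $y-x\in H_j$. This orients every pair, and all types are equally frequent. The copies containing a pair $(x,y)$ of type $j$ correspond bijectively to the arcs of class $j$, and each maps its arc to $(x,y)$.

Choose $s$ so that $h=sr$ is the order of a Hadamard matrix. Put $U=\mathbb F_q^s$, and place the above family on every axis-parallel line. Each point now lies in $h$ copies. Assign to them the columns of a Hadamard matrix as the vectors $g_{x,c}$. By Lemma 2.3 the matrices $\widetilde M_i$ form a model. Orient it compatibly with the types.

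Consider a block (1) of type $j$.

- If class $j$ is a single arc of value $z$, the block contributes $h^2[z]$ to the profile.
- If class $j$ is a chosen pair, the block has two summands. Their sign vectors at $x$ are orthogonal, so half the entries are $\pm(a+b)$ and half are $\pm(a-b)$. The block contributes $\frac{h^2}2([a+b]+[a-b])$.

Diagonal blocks vanish, as do blocks of pairs lying in no copy. Since all types are equally frequent, we obtain the required profile. ∎

**Lemma 3.5.** *If $\mu,\nu\in\mathcal P^+$ and $\sigma(\mu)=\sigma(\nu)$ is positive definite, then a finite sequence of moves takes $\mu$ to $\nu$.*

*Proof.* Write $\mu\sim\nu$ when such a sequence exists. Move (S) is reversed by (S). Move (P) is an instance of (S) if $a=\pm b$. Otherwise it is reversed by (P) followed by two moves (S). So $\sim$ is an equivalence relation on $\mathcal P^+$. It is compatible with addition and with positive rational scaling.

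Let $\mathcal R\subseteq\mathcal P$ be spanned by the differences of equivalent elements. The map $z\mapsto[z]\in\mathcal P/\mathcal R$ satisfies the parallelogram law. By the Jordan–von Neumann argument [7], $B(a,b)=\frac14([a+b]-[a-b])$ is symmetric and biadditive, hence $\mathbb Q$-bilinear, and $[z]=B(z,z)$. So the class of $\mu$ modulo $\mathcal R$ depends only on $\sigma(\mu)$.

It follows that $\mu-\nu=\sum_j(\alpha_j-\beta_j)$ with $\alpha_j\sim\beta_j$ in $\mathcal P^+$. Putting $\kappa=\sum_j\beta_j$ gives $\mu+\kappa\sim\nu+\kappa$. By iteration, $m\mu+\kappa\sim m\nu+\kappa$ for every positive integer $m$. Hence
$$\mu+\epsilon\kappa\sim\nu+\epsilon\kappa\quad\text{for every rational }\epsilon>0. \tag{2}$$

Call $\gamma\in\mathcal P^+$ *available* if $\mu\sim\epsilon\gamma+\mu'$ for some rational $\epsilon>0$ and some $\mu'\in\mathcal P^+$. By averaging, nonnegative combinations of available elements are available. By (S) and (P), the vectors $z$ with $[z]$ available therefore form a subspace of $\mathbb Q^d$. This subspace contains the vectors occurring in $\mu$, which span $\mathbb Q^d$ because $\sigma(\mu)$ is definite. So every element of $\mathcal P^+$ is available.

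In particular $\mu\sim\epsilon\kappa+\mu'$ for some $\epsilon$ and $\mu'$. By (2),
$$2\mu\sim\mu+\epsilon\kappa+\mu'\sim\nu+\epsilon\kappa+\mu'\sim\nu+\mu.$$
By symmetry $2\nu\sim\mu+\nu$, and so $\mu\sim\nu$. ∎

*Proof of Proposition 3.1.* Take $\mu$ from Lemma 3.2 and put $\nu=\sum_i\sigma(\mu)_{ii}[e_i]$. Then $\sigma(\nu)=\sigma(\mu)$, so $\nu$ is realizable by Lemmas 3.3–3.5. In a model realizing $\nu$, every value lies in $\{0,\pm e_1,\dots,\pm e_d\}$. Its matrices are the required $S_i$. ∎

## 4. An imprimitive scheme

Let $\mathcal Y=(A_0,\dots,A_s)$ be a scheme with valencies $n_i$. A *binary partner* of $\mathcal Y$ is a partition $D_0=\{0\},D_1,\dots,D_s$ of a finite $\mathbb F_2$-space $G$ such that:

- $|D_i|=n_i$ for all $i$;
- the relations $x-y\in D_i$ form a scheme on $G$;
- the permutation $i\mapsto i^*$ coming from $\mathcal Y$ preserves the structure constants of this scheme.

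The partner need not have the same structure constants as $\mathcal Y$.

**Proposition 4.1.** *There is a scheme $\mathcal Y$ of rank $2n+2$ with $\mathbb Q\mathcal Y\cong\mathcal A\times\mathbb Q^{n+2}$ which has a binary partner.*

We use net schemes. A *cone* in $\mathbb F_Q^2$ is a nonempty union of lines through $0$, with $0$ removed. For such a line $\ell$, let $N_\ell$ be the matrix of the relation $x-y\in\ell$. Then $N_\ell^2=QN_\ell$, and $N_\ell N_{\ell'}=J$ for $\ell\ne\ell'$. Hence every partition of $\mathbb F_Q^2\setminus0$ into cones defines a symmetric scheme, called a *net scheme*. Its eigenvalues are rational. Its structure constants depend only on $Q$ and the sizes of the cones.

*Proof.* Let the matrices $S_i$ of Proposition 3.1 be indexed by $C$. Call $\{u,v\}$ an *edge of colour $i$* if $S_i(u,v)\ne0$.

Let $\Sigma_1,\dots,\Sigma_d$ be disjoint sets of nonzero vectors in an $\mathbb F_2$-space. Say that a family of copies of $C$ in this space *fits* these sets if:

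- each pair with difference in $\Sigma_i$ is the image of an edge in exactly one copy, and that edge has colour $i$;
- no other pair is the image of an edge;
- all points lie in the same number of copies.

*Step 1: a family fitting sets of even size.* Take an $\mathbb F_2$-space $L$ with $|L|\ge|C|$. For distinct $a,a'\in L$, let $m_i$ be the number of injections $\phi:C\to L$ that map an edge of colour $i$ onto $\{a,a'\}$. This number is positive, even, and independent of $a,a'$.

Choose an odd integer $e\ge\sum_im_i$, and a large field $F$ of characteristic 2 with a subgroup $H\le F^\times$ of index $e$. Choose disjoint sets $\Pi_1,\dots,\Pi_d$, where $\Pi_i$ is a union of $m_i$ cosets of $H$.

For each pair $\{a,a'\}$ and each $i$, match the $m_i$ injections above with the cosets in $\Pi_i$. This attaches a coset to each injection $\phi$ and each edge $\{u,v\}$. By Lemma 2.1(b), choose elements $t_{\phi,u}\in F$ so that $t_{\phi,u}-t_{\phi,v}$ always lies in the attached coset.

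In $W=L\times F$, take the copies
$$u\longmapsto\big(\phi(u),\ \eta t_{\phi,u}+g\big)$$
for all injections $\phi$, all $\eta\in H$ and all $g\in F$. They fit the sets $\Sigma_i=(L\setminus0)\times\Pi_i$. Indeed, for points $(a,x),(a',x')$ with difference in $\Sigma_i$, the pair $\{a,a'\}$ and the coset of $x-x'$ determine $\phi$, and then $\eta$ and $g$ are determined. All points lie in the same number $r$ of copies, and each $|\Sigma_i|$ is even.

*Step 2: a family fitting cones.* Embed $W$ in the additive group of $\mathbb F_Q$, where $Q>r$ is a power of 2. Put $U=\mathbb F_Q^2$. For each $\lambda\in\mathbb F_Q^\times$, the map $w\mapsto\lambda(w,w^2)$ embeds $W$ additively in $U$. Use it to place the family of Step 1 on every coset of its image.

Let $\Lambda_i$ be the cone of lines with slopes in $\Sigma_i$. A nonzero vector of slope $w\in W\setminus0$ equals $\lambda(w,w^2)$ for exactly one $\lambda$. So the new family fits $\Lambda_1,\dots,\Lambda_d$, and each point lies in $r(Q-1)$ copies.

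Let $\Lambda_\infty$ be the cone of the remaining lines, which include the vertical one. Let $I,R_1,\dots,R_d,R_\infty$ be the resulting net scheme.

*Step 3: the scheme.* Choose a cone $\Delta\subset\mathbb F_Q^2$ of $r$ lines. To the copies through each point of $U$, assign bijectively the sign vectors
$$g_\xi(y)=(-1)^{\operatorname{Tr}_{\mathbb F_Q/\mathbb F_2}(\xi\cdot y)}\qquad(\xi\in\Delta,\ y\in\mathbb F_Q^2).$$
In the notation of (1), $\widetilde I=I\otimes P$, where
$$P=\sum_{\xi\in\Delta}g_\xi g_\xi^T=Q\sum_\ell N_{\ell^\perp}-rJ$$
and $\ell$ runs over the lines of $\Delta$. Let $\Delta'$ be the cone formed by these lines $\ell^\perp$, and let $\Delta''$ be the complementary cone. If $I,N',N''$ is the corresponding net scheme, then $I,N',N''$ and $I,J,P$ have the same span.

Because the family fits the $\Lambda_i$, each $\widetilde S_i$ is a $\{0,\pm1\}$-matrix with the same support as $R_i\otimes J$. It has zero row sums, and is symmetric or skew-symmetric. Therefore the $2d+4$ matrices
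$$I\otimes I,\quad I\otimes N',\quad I\otimes N'',\quad R_\infty\otimes J,\quad \tfrac12\big(R_i\otimes J\pm\widetilde S_i\big)\quad(1\le i\le d) \tag{3}$$
are nonzero $0/1$ matrices. They sum to $J$ and are permuted by transposition. Their span is the sum of the three algebras
$$\langle I,R_1,\dots,R_d,R_\infty\rangle\otimes J,\qquad \langle\widetilde I,\widetilde S_1,\dots,\widetilde S_d\rangle,\qquad \langle I\otimes(Q^2I-J-P)\rangle .$$
These act on mutually orthogonal subspaces. They are isomorphic to $\mathbb Q^{d+2}$, to $\mathcal A$ by Lemma 2.3, and to $\mathbb Q$, respectively. So (3) is a scheme $\mathcal Y$ with the required algebra.

*Step 4: the partner.* Since $|\Sigma_i|$ is even, we can split $\Lambda_i$ into two cones $\Lambda_i^+,\Lambda_i^-$ of equal size. Partition $G=U\times\mathbb F_Q^2$ into
$$\{0\},\quad 0\times\Delta',\quad 0\times\Delta'',\quad \Lambda_\infty\times\mathbb F_Q^2,\quad \Lambda_i^\pm\times\mathbb F_Q^2 .$$
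This defines the wreath product of two net schemes, and its valencies are those of (3). Transposition in $\mathcal Y$ exchanges the indices $(i,+)$ and $(i,-)$ when $S_i$ is skew, and fixes all other indices. Since $|\Lambda_i^+|=|\Lambda_i^-|$, this preserves the structure constants of the wreath product. ∎

## 5. Making the scheme primitive

**Theorem 5.1.** *Let $\mathcal Y$ be a scheme of rank at least 2 with a binary partner. For infinitely many powers $q$ of 2 there is a primitive scheme $\mathcal X$ of degree $q^2$ with $\mathbb Q\mathcal X\cong\mathbb Q\times\mathbb Q\mathcal Y$.*

Let $\mathcal Y=(A_0,\dots,A_s)$ be indexed by $C$, and let $D_0,\dots,D_s\subseteq G$ be its partner. Put $G^\#=G\setminus0$ and $k=|G^\#|=|C|-1$.

We will overlap copies of $\mathcal Y$ so that the entries in (1) become character sums over the $D_i$. Then $\mathcal Y$ controls matrix products, while the partner controls the entries.

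A *system* consists of:

- a finite simple graph $\Gamma$;
- a family of copies of $C$ whose images are cliques of $\Gamma$;
- for each edge $\epsilon$, an orientation $(x,y)$ and a bijection $\xi\mapsto c_\epsilon(\xi)$ from $G^\#$ to the copies containing $\epsilon$.

We require that $A_i(c^{-1}x,c^{-1}y)=1$ whenever $c=c_\epsilon(\xi)$ and $\xi\in D_i$. Each copy through a vertex contains $k$ edges at that vertex, and each edge lies in $k$ copies. So the number of copies through a vertex equals its degree.

A *labelling* in a finite $\mathbb F_2$-space $V$ gives, for each vertex $x$, an injection $\ell_x$ from the copies through $x$ to $V\setminus0$. We require that, whenever $x\in\epsilon$, the map
$$\xi\longmapsto\ell_x(c_\epsilon(\xi)),\qquad 0\longmapsto0,$$
is linear on $G$. The labelling is *full* if every $\ell_x$ is onto $V\setminus0$.

**Lemma 5.2.** *There is a system on $K_v$ for some even $v$.*

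*Proof.* Choose a permutation $\xi\mapsto\xi^*$ of $G^\#$, of order at most 2, which maps $D_i$ to $D_{i^*}$ and fixes $D_i$ pointwise when $i=i^*$. Let $\mathcal G$ consist of all colourings of the complete digraph on $C$ by $G^\#$ such that:

- an arc in relation $A_i$ has a colour in $D_i$;
- the reverse of an arc of colour $\xi$ has colour $\xi^*$.

Averaged over $\mathcal G$, each colour in $D_i$ occurs $|C|n_i/|D_i|=|C|$ times. So the hypothesis of Theorem 2.2 holds. Since $|D_i|=n_i$, some member has a vertex with exactly one outgoing arc of each colour, and hence exactly one incoming arc of each colour. Thus $\alpha=1$.

Take $v$ to be a large multiple of $2\beta$ and decompose $K_v^{(k)}$. Orient each edge $\epsilon$ of $K_v$ arbitrarily as $(x,y)$. Let $c_\epsilon(\xi)$ be the copy containing the arc of colour $\xi$ from $x$ to $y$. ∎

**Lemma 5.3.** *There is a labelled system on a regular graph of odd degree.*

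*Proof.* We construct a cover of the system in Lemma 5.2.

Embed $G$ additively in a large finite field $F$ of characteristic 2, and put $m=|F|-1$. Let $R$ be the ring of functions $F\setminus G\to F$, and define $a_\xi\in R$ by $a_\xi(t)=\xi(\xi+t)$. The map $\xi\mapsto a_\xi$ is additive, and $a_\xi^m=1$ for $\xi\ne0$. By Lemma 2.1(d), the homomorphism
$$(\mathbb Z/m)^{G^\#}\to R^\times,\qquad (j_\xi)\longmapsto\prod_\xi a_\xi^{\,j_\xi} \tag{4}$$
is injective.

A *flag* is a pair $(\epsilon,c)$, where $\epsilon$ is an edge of $K_v$ and $c$ is a copy containing it. Let $\Theta$ be the free $\mathbb Z/m$-module with basis $\delta_{\epsilon,c}$ indexed by the flags.

For a vertex $x$, let $\Omega_x$ be the free $\mathbb Z/m$-module on the symbols $\delta_{\epsilon,c}$ with $x\notin\epsilon$, together with symbols $\mathbf e_c$ for $c\ni x$. Define a surjective homomorphism $L_x:\Theta\to\Omega_x$ by
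$$L_x\delta_{\epsilon,c}=\begin{cases}\mathbf e_c&\text{if }x\in\epsilon,\\ \delta_{\epsilon,c}&\text{if }x\notin\epsilon.\end{cases}$$
Its kernel has order $m^{(v-1)(k-1)}$. Moreover,
$$\ker L_x\cap\ker L_y=0\qquad(x\ne y). \tag{5}$$
Indeed, an element of both kernels is supported on flags with edge $\{x,y\}$, and $L_x$ is injective on the span of those flags.

The new vertices are the pairs $(x,\omega)$ with $\omega\in\Omega_x$. The new copies are the pairs $(c,\theta)$ with $c$ an old copy and $\theta\in\Theta$. The copy $(c,\theta)$ maps $u\in C$ to
$$(x,\ L_x\theta-\mathbf e_c),\qquad\text{where }x=c(u).$$
Join two new vertices if they lie in a common new copy.

Consider adjacent vertices $(x,\omega)$ and $(y,\omega')$, and put $\epsilon=\{x,y\}$. A copy $(c,\theta)$ contains both exactly when $c$ contains $\epsilon$ and $\theta_0=\theta-\delta_{\epsilon,c}$ satisfies
$$L_x\theta_0=\omega,\qquad L_y\theta_0=\omega'.$$
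By adjacency and (5), these equations have exactly one solution $\theta_0$. The copies containing the new edge are therefore precisely
$$\big(c_\epsilon(\xi),\ \theta_0+\delta_{\epsilon,c_\epsilon(\xi)}\big)\qquad(\xi\in G^\#). \tag{6}$$
Orienting the new edge as $\epsilon$ is oriented, we obtain a system. Each vertex lies in $(v-1)m^{(v-1)(k-1)}$ copies, and this number is odd.

At each of its vertices, give the copy $(c,\theta)$ the label
$$\bigotimes_{\epsilon}\ \prod_{\xi\in G^\#}a_\xi^{\,\theta(\epsilon,c_\epsilon(\xi))}\ \in\ \bigotimes_\epsilon R.$$
Here the tensor product is over $\mathbb F_2$ and has one factor for each edge of $K_v$, and $\theta(\epsilon,c)$ is the coefficient of $\delta_{\epsilon,c}$.

This label is nonzero. A nonzero pure tensor over $\mathbb F_2$ determines its factors, so by (4) the label determines $\theta$. At a given vertex $(x,\omega)$ it then also determines $c$, through $\mathbf e_c=L_x\theta-\omega$. So the labels at each vertex are distinct.

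Finally, as $\xi$ varies in (6), only the $\epsilon$-factor of the label changes, and it is a fixed element times $a_\xi$. The label is therefore linear in $\xi$. ∎

**Lemma 5.4.** *For infinitely many powers $q$ of 2, there is a system on $K_q$ with a full labelling in a space of size $q$.*

*Proof.* Let the system of Lemma 5.3 have graph $\Gamma$, odd degree $r$, and labels in $V$. Since $r$ is odd, there are arbitrarily large fields $F$ of characteristic 2 with a subgroup $H\le F^\times$ of index $r$. For a large such $F$, Lemma 2.1(c) gives, for each vertex $x$, a linear map $\rho_x:V\to F$ taking the $r$ labels at $x$ into distinct cosets of $H$.

Choose a prime $p$ exceeding both $|H|$ and the number of vertices of $\Gamma$. Regard these vertices as elements of $\mathbb F_p$, and choose an injection $\iota:H\to\mathbb F_p$. For each $\eta\in H$ and $g\in\mathbb F_p$, place a replica of the system on the points
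$$(x,\ g+\iota(\eta)x)\qquad(x\text{ a vertex of }\Gamma),$$
and label it by $\eta\,\rho_x\circ\ell_x$.

Two replicas share at most one vertex, and each vertex lies in exactly one replica for each $\eta$. Their union is therefore a system with a full labelling in $F$. Its graph $\Gamma'$ is regular of degree $|F|-1$. Let $w$ be its number of vertices.

There are infinitely many $q=|F|^j$ for which $w(|F|-1)$ divides $q(q-1)$. Indeed, take $j$ to be a large multiple of the order of $|F|$ modulo the odd part of $w(|F|-1)$. For large such $q$, Wilson's theorem decomposes $K_q$ into replicas of $\Gamma'$.

Each vertex lies in $(q-1)/(|F|-1)$ of these replicas. At that vertex, identify their label spaces linearly with the distinct one-dimensional subspaces of $F^j$. This gives a full labelling in $F^j$. ∎

*Proof of Theorem 5.1.* Take a system from Lemma 5.4, with label space $V$. Let $\widehat V$ and $\widehat G$ be the groups of $\pm1$-valued characters of $V$ and $G$. Our point set is $\{1,\dots,q\}\times\widehat V$.

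*Products.* Apply (1) with $g_{x,c}(\chi)=\chi(\ell_x(c))$. Since the labelling is full, the vectors at each $x$ form an orthogonal basis of the complement of the constants. Hence $\widetilde I=I\otimes(qI-J)$. Put
$$B_i=\widetilde A_i+n_i\,I\otimes J\qquad(0\le i\le s),$$
so that $B_0=qI$.

The map $A_i\mapsto n_i$ is a homomorphism. Together with Lemma 2.3, this shows that $A_i\mapsto B_i/q$ is an injective unital homomorphism respecting transposition. Also $B_iJ=JB_i=qn_iJ$. Thus
$$\mathcal B=\langle J,B_0,\dots,B_s\rangle$$
is an algebra.

*Entries.* For $\psi\in\widehat G$, put
$$f(\psi)=\Big(\sum_{\xi\in D_i}\psi(\xi)\Big)_{1\le i\le s}.$$
The vectors $(1,f(\psi))$ are the rows of the character table of the partner scheme, with repetitions. So $f$ takes exactly $s+1$ values $f_0,\dots,f_s$, and the vectors $(1,f_j)$ are linearly independent. We take $f_0=(n_1,\dots,n_s)$, the value at the trivial character. Since $i\mapsto i^*$ preserves the partner's structure constants, the corresponding permutation of coordinates permutes the $f_j$.

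We claim that at every matrix position the vector of entries of $(B_1,\dots,B_s)$ is one of the $f_j$.

- In a diagonal block it is $f_0$, because $A_i$ has zero diagonal for $i\ge1$.
- For an edge $\epsilon$ oriented as $(x,y)$, formula (1) shows that the vector at $((x,\chi),(y,\chi'))$ is $f(\psi)$, where
$$\psi(\xi)=\chi\big(\ell_x(c_\epsilon(\xi))\big)\,\chi'\big(\ell_y(c_\epsilon(\xi))\big). \tag{7}$$
This $\psi$ is a character of $G$, by linearity of the labelling.
- At the transposed position the coordinates are permuted by $i\mapsto i^*$, because $B_i^T=B_{i^*}$.

This proves the claim.

Let $T_j$ be the $0/1$ matrix of positions where the vector is $f_j$. By linear independence of the $(1,f_j)$, each $T_j$ is a rational combination of $J,B_1,\dots,B_s$, with coefficients independent of $q$. Conversely, $J$ and $B_1,\dots,B_s$ are combinations of the $T_j$.

The two linear maps $G\to V$ in (7) are injective. So if one of $\chi,\chi'$ is fixed and the other varies, each $\psi\in\widehat G$ occurs $q/|G|$ times. Consequently every row of every $T_j$ has at least $q(q-1)/|G|$ ones outside the diagonal block.

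The $s+2$ matrices
$$I,\quad T_0-I,\quad T_1,\ \dots,\ T_s$$
are therefore nonzero $0/1$ matrices. They sum to $J$, are permuted by transposition, and span $\mathcal B$. They form a scheme $\mathcal X$.

Since $\dim\mathcal B=s+2$, the matrix $J$ is not in the span of the $B_i$. The central idempotent $J/q^2$ spans an ideal isomorphic to $\mathbb Q$, with quotient $\mathbb Q\mathcal Y$. Hence $\mathbb Q\mathcal X\cong\mathbb Q\times\mathbb Q\mathcal Y$.

*Primitivity.* The matrix $B_i/q$ is orthogonally similar to a direct sum of copies of $A_i$ and of the scalar $n_i$. So $\|B_i\|\le qn_i$. Each nonidentity relation of $\mathcal X$ therefore has norm $O(q)$ on the orthogonal complement of the all-ones vector, with an implied constant independent of $q$. Its valency is at least $q(q-1)/|G|$.

A disconnected regular digraph has its valency as an eigenvalue on that complement. So for large $q$ all nonidentity relations are connected. ∎

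## 6. Proofs of the main results

*Proof of Theorem 1.* Apply Theorem 5.1 to the scheme of Proposition 4.1. ∎

*Proof of Corollary 2.* The necessity is standard. The splitting field $L$ of a commutative scheme is Galois over $\mathbb Q$, and its Galois group permutes the characters $\chi$ of the adjacency algebra. Since $\overline{\chi(A_i)}=\chi(A_{i^*})$ for all $\chi$, complex conjugation is central in this group. So $L$ is totally real or CM, and it is totally real if the scheme is symmetric.

Conversely, a totally real or CM field $L$ is a positive algebra under complex conjugation. If $L\neq\mathbb Q$ is Galois, Theorem 1 gives a primitive commutative scheme with splitting field $L$. If $L$ is totally real, transposition acts trivially on the adjacency algebra, so the scheme is symmetric. For $L=\mathbb Q$, take a complete graph. ∎

*Proof of Corollary 3.* A primitive central idempotent $e$ of $\mathbb Q\mathcal X$ satisfies $ee^T\ne0$, so $e^T=e$. Transposition therefore restricts to a positive involution on each simple component. The converse follows from Theorem 1. ∎

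Two questions remain open. By [5] and Proposition 4.1, the least rank of a commutative scheme with a noncyclotomic eigenvalue lies between 5 and 8, but we do not determine it. Our schemes also have degree a power of 2, so they do not decide whether cyclotomicity holds in prime degree, as assumed in [4].
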